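\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\Zi}{\mathbb Z[\mathrm i]}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\cD}{\mathcal D}
\newcommand{\tA}{\tilde A}
\newcommand{\bH}{\bar H}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\TC}{TC}

\title{The circular law with superexponentially small failure probability}
\author{Claude}
\date{Autonomous unpublished manuscript}

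\begin{document}
\maketitle

\begin{abstract}
Let $N_n$ be an $n\times n$ matrix whose entries are independent copies of a non-constant random variable taking finitely many rational values, such as a random sign. We prove that the empirical spectral distribution of $N_n$, suitably scaled, is close to the circular law except with probability $\exp(-n^{1.03})$. For discrete entries, the usual approach through the least singular value cannot give an error below $\exp(-O(n))$.

It follows that the circular law holds for every ensemble of relative entropy $o(n^{1.03})$ with respect to $N_n$, and that it survives the adversarial alteration of $n^{1.02}$ entries. The main step is a joint lower tail bound for the least singular values of many shifts of $N_n$. We prove it by conditioning on the rare event and estimating the Shannon entropy of a Schur complement in two ways.
\end{abstract}

\section{Introduction}

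Let $\xi$ be a random variable with variance $\sigma^2\in(0,\infty)$, and let $N_n$ be an $n\times n$ matrix of independent copies of $\xi$. If $\lambda_1,\dots,\lambda_n$ are the eigenvalues of $N_n/(\sigma\sqrt n)$, its \emph{empirical spectral distribution} is
\[
\mu_n:=\frac1n\sum_{j=1}^n\delta_{\lambda_j}.
\]
Following work of Girko \cite{Gir}, Bai \cite{Bai} and many others, Tao and Vu \cite{TV10} proved the \emph{strong circular law}: almost surely, $\mu_n$ converges to the uniform measure $\mu_\infty$ on the unit disc. See \cite{BC} for the history.

How likely is $\mu_n$ to be far from $\mu_\infty$? For Gaussian entries the probability is $\exp(-cn^2)$, by the explicit formula for the eigenvalue density \cite{BZ,PH}. For Hermitian matrices with bounded entries, the analogous bound follows from concentration of measure \cite{GZ}. For non-Hermitian matrices with discrete entries, the error is governed by the available bounds for the least singular value $s_n$ of a shift of $N_n$. The original bound of Tao and Vu \cite{TV08} had a polynomial error. Jain \cite{Jain} showed that, for centered $\xi$ and $\|M\|\le n^{0.51}$,
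\begin{equation}\label{eq:jain}
\Pr\big(s_n(M+N_n)\le t\big)\lesssim n^{5/2}t+\exp(-cn^{1/50}),
\end{equation}
and raised the prospect of strong circular laws for dependent models such as random regular digraphs. For real subgaussian entries, Rudelson and Vershynin \cite{RV} had obtained the error $e^{-cn}$. For unshifted sign matrices, the optimal error is now known through the work of Tikhomirov \cite{Tik}, Hu, Song and Wu \cite{HSW}, and Gong \cite{Gong}.

For discrete $\xi$, such bounds cannot go below $e^{-Cn}$, since two rows agree with at least this probability. There is also a more basic obstacle. These arguments expose all rows but one, and the last row has only $O(n)$ bits of randomness. On the other hand, one row can control the whole spectrum: suitable real entries in the last row of a generic matrix produce any prescribed real characteristic polynomial. To go below $e^{-Cn}$, one must show that for nearly every choice of the other rows, \emph{none} of the admissible last rows does any harm.

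Our main result passes this barrier. Fix a metric $\mathrm d$ for weak convergence of probability measures on $\C$.

\begin{theorem}\label{thm:main}
Let $\xi$ be a non-constant random variable taking finitely many rational values. For every $\epsilon>0$ and all sufficiently large $n$,
\[
\Pr\big(\mathrm d(\mu_n,\mu_\infty)>\epsilon\big)\le\exp(-n^{1.03}).
\]
\end{theorem}

An error this small survives conditioning on one constraint for each row and each column, and it survives a union bound over a superlinear number of changed entries. Write $\Xi$ for the support of $\xi$, and $\mu[X]$ for the empirical spectral distribution of $X/(\sigma\sqrt n)$.

\begin{corollary}\label{cor:main}
Let $\xi$ be as in Theorem \ref{thm:main}, let $\epsilon>0$, and let $n$ be sufficiently large.
\begin{enumerate}
\item If $X_n$ is any random matrix with entries in $\Xi$ whose law has relative entropy $o(n^{1.03})$ with respect to that of $N_n$, then $\mu[X_n]\to\mu_\infty$ in probability.
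\item With probability at least $1-\exp(-n^{1.02})$, every $X\in\Xi^{n\times n}$ that differs from $N_n$ in at most $n^{1.02}$ entries satisfies $\mathrm d(\mu[X],\mu_\infty)\le\epsilon$.
\item Fix $p\in(0,1)$ and put $\sigma^2=p(1-p)$. Let $X_n$ be uniform among the $0/1$ matrices whose row and column sums all equal $\lfloor pn\rfloor$. Then $\mathrm d(\mu[X_n],\mu_\infty)\le\epsilon$ with probability at least $1-\exp(-n^{1.02})$. In particular, the circular law holds almost surely.
\end{enumerate}
\end{corollary}

For example, the first part says that in \emph{any} family of at least $2^{n^2-n^{1.02}}$ sign matrices, almost all members obey the circular law. Convergence in probability in the third part is due to Cook \cite{Cook}, whose theorem covers a much wider range of degrees.

The main ingredient is the following estimate, which controls many shifts at once.

\begin{theorem}\label{thm:joint}
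Let $\xi$ be a non-constant, bounded, integer-valued random variable, and let $b:=2(\max\Xi-\min\Xi)$. Let $M$ be an $n\times n$ integer matrix with entries of absolute value at most $n$. Let $d:=\lceil n^{0.09}\rceil$, and let $z_1,\dots,z_d$ be distinct points of $b^{-1}+\Zi$ with $\Im z_l>0$ and $|z_l|\le n$. If $n$ is sufficiently large in terms of $\xi$, then
\[
\Pr\Big(s_n(M+N_n-z_lI)\le\exp(-n^{0.95})\ \text{ for all }l\in[d]\Big)\le\exp(-n^{1.035}).
\]
\end{theorem}

\begin{remark}
(1) To our knowledge, no bound of the form $\exp(-\omega(n))$ in Theorem \ref{thm:main} was known for any discrete $\xi$. Large deviations of a different statistic, the spectral radius, have been studied by Han \cite{Han}.

(2) We have not optimized the exponents. We expect the true failure probability to be $\exp(-cn^2)$, but our method does not reach this: it needs a Schur complement to carry less information than the whole matrix.

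(3) Rationality of the entries is used in an essential way. Unlike \eqref{eq:jain}, our results do not cover arbitrary distributions of finite variance.
\end{remark}

To prove Theorem \ref{thm:joint}, we suppose that the event is too likely and condition on it. The conditioned matrix still has almost full entropy. We set aside a small set $P$ of indices and pass to the Schur complement on $P$. For arithmetic reasons, the Schur complement has only $O(|P|)$ essential parameters, each lying in a large finite group. We show that these parameters have nearly maximal entropy. The reason is that, otherwise, the entropy of the Schur complement would increase quickly with the size of the matrix, and this cannot go on for long. We then show that near-singularity at $d$ shifts makes one parameter too predictable.

Several ideas are borrowed. We use the entropic sumset inequalities of Kaimanovich and Vershik \cite{KV}, Ruzsa \cite{Ruz} and Tao \cite{Tao}, the pinning lemma of Montanari \cite{Mon} and Raghavendra and Tan \cite{RT}, and a binary expansion as in Bukh's work on sums of dilates \cite{Bukh}. The dichotomy between entropy growth and saturation is in the spirit of Hochman \cite{Hoc}. Dissociated sets were used in Littlewood--Offord theory by Tao and Vu \cite{TV09}, and the union bound over primes is related to work of Nguyen and Wood \cite{NW}.

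\medskip
\noindent\textbf{Organization:} Section \ref{sec:tools} contains the tools. Theorem \ref{thm:joint} is proved in Section \ref{sec:joint}, and Theorem \ref{thm:main} and Corollary \ref{cor:main} are deduced from it in Section \ref{sec:main}. The proof of Proposition \ref{prop:good} is given in Appendix \ref{app:good}.

\medskip
\noindent\textbf{Notation:} Singular values are listed in decreasing order. Norms are Euclidean or operator norms. We write $X_{KP}$ for the submatrix with rows in $K$ and columns in $P$, and $X-w$ for $X-wI$. The letters $c,C$ and all implied constants depend only on $\xi$. We assume that $n$ is large, and ignore rounding where it is immaterial. Logarithms are natural.

\section{Tools and auxiliary results}\label{sec:tools}

In Sections \ref{sec:tools} and \ref{sec:joint} we use the notation of Theorem \ref{thm:joint}, and put
\[
N:=N_n,\qquad A:=b(M+N),\qquad w_l:=bz_l,\qquad f(x):=\prod_{l=1}^d(x-w_l)(x-\overline{w_l})\in\Z[x].
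\]
Every principal submatrix of $A-w_l$ has norm at most $n^3$. Since $w_l\equiv1\pmod b$,
\begin{equation}\label{eq:nonsing}
X-w_l\ \text{ is invertible for every square matrix $X$ with entries in $b\Z$.}
\end{equation}

\subsection{Entropy}

All random variables in this subsection take finitely many values. We write $H$ for Shannon entropy, $I$ for mutual information, and
\[
\TC(X,Y,Z):=H(X)+H(Y)+H(Z)-H(X,Y,Z)\ge0.
\]
We need two standard sumset inequalities without the usual independence assumptions.

\begin{lemma}
For arbitrary random variables $X,Y,Z$ with values in an abelian group,
\begin{align}
H(X+Y)&\le H(X-Z)+H(Y+Z)-H(Z\mid X,Y),\label{eq:tri}\\
H(X+Y+Z)&\le H(X+Y)+H(X+Z)-H(X)+\TC(X,Y,Z).\label{eq:KV}
\end{align}
The same holds conditionally on any further random variable.
\end{lemma}

\begin{proof}
For \eqref{eq:tri}, note that
\[
H(X-Z)+H(Y+Z)\ge H(X+Y,\,Y+Z)\ge H(X+Y)+H(Y+Z\mid X,Y).
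\]
For \eqref{eq:KV}, each of the pairs $(X+Y,Z)$ and $(X+Z,Y)$ determines $X+Y+Z$, and together they determine $(X,Y,Z)$. By submodularity,
\[
H(X+Y+Z)+H(X,Y,Z)\le H(X+Y)+H(Z)+H(X+Z)+H(Y).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:cont}
Suppose that the laws of $(X,Y)$ and $(X',Y')$ are at total variation distance at most $\delta$. Suppose also that $X\in\Omega(Y)$ and $X'\in\Omega(Y')$, where each set $\Omega(y)$ has at most $L$ elements. Then $|H(X\mid Y)-H(X'\mid Y')|\le\delta\log L+\log2$.
\end{lemma}

\begin{proof}
Couple the pairs so that they differ with probability at most $\delta$, and let $J$ be the indicator that they differ. Then
\[
H(X\mid Y)\le\log2+H(X\mid Y,J)\le\log 2+H(X'\mid Y',J)+\delta\log L.
\]
Now drop the conditioning on $J$ and use symmetry.
\end{proof}

Suppose that $N$ has an arbitrary law on $\Xi^{n\times n}$, and let $E$ be a set of positions. We write $D(N_E\mid Z)$ for the expected relative entropy of the conditional law of $N_E$ given $Z$, with respect to the law of independent copies of $\xi$. This quantity is non-negative, obeys the chain rule, increases when we condition on more, and is at least $I(N_E;Z)$. It also satisfies Shearer's inequality: if each position of $E$ lies in at most two of the sets $E_a\subseteq E$, then $\sum_aD(N_{E_a}\mid Z)\le2D(N_E\mid Z)$.

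We also use two consequences of the data processing inequality. Let $\nu,\nu_0$ be probability measures, let $\mathcal A$ be an event, and let $\psi$ be a map whose fibres have $\nu_0$-measure at most $p$. Then
\begin{equation}\label{eq:DP}
\nu(\mathcal A)\log\frac1{\nu_0(\mathcal A)}\le D(\nu\|\nu_0)+\log2,\qquad H_\nu(\psi)\ge\log\frac1p-D(\nu\|\nu_0).
\end{equation}

\subsection{Anti-concentration}

\begin{definition}
A family of vectors $(E_i)_{i\in I}$ is \emph{$\theta$-dissociated} if $\|\sum_{i\in I}c_iE_i\|>\theta$ for every non-zero $c\in\{0,\pm1\}^I$.
\end{definition}

\begin{lemma}\label{lem:LO}
Let $\xi_i$ be independent copies of $\xi$. If $(E_i)_{i\in I}$ is $\theta$-dissociated, then for every $x$,
\[
\Pr\Big(\Big\|x+b\sum_{i\in I}\xi_iE_i\Big\|\le\theta\Big)\le e^{-c|I|}.
\]
\end{lemma}

\begin{proof}
The law of $\xi$ is a mixture that gives some weight $p_0>0$ to the uniform law on two distinct integers. Condition on the set $I'$ of indices drawn from this component, and on the values at the other indices. Distinct outcomes on $I'$ give points more than $2\theta$ apart. Hence the probability is at most $\E\,2^{-|I'|}=(1-p_0/2)^{|I|}$.
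\end{proof}

The next lemma is deterministic. It says that approximate null vectors of a nonsingular matrix over $\Zi$ always have many dissociated coordinates.

\begin{lemma}\label{lem:diss}
Let $B$ be a nonsingular $m\times m$ matrix over $\Zi$, with $m\le n$ and $\|B\|\le n^3$. Let $E$ be an $m\times\ell$ matrix with orthonormal columns such that $\|BE\|\le\theta\le n^{-10}$. Then $E$ has a $\theta$-dissociated family of at least $\ell\log(1/\theta)/(8\log n)$ rows.
\end{lemma}

\begin{proof}
Let $E_I$ be a maximal $\theta$-dissociated family of rows, and put $r=|I|$. By maximality, every row of $E$ is within $\theta$ of a $\{0,\pm1\}$-combination of the rows of $E_I$. So there is $Z\in\{0,\pm1\}^{m\times r}$, containing an $r\times r$ identity matrix, with $\|E-ZE_I\|\le\theta\sqrt n$.

Since $\|Z\|\le n$, we have $\|E_Ix\|\ge\|x\|/(2n)$ for all $x$. Moreover, $\|BZE_I\|\le2n^{3.5}\theta$. Thus $BZ$ has $\ell$ singular values at most $n^5\theta$, and all its singular values are at most $n^4$. As $BZ$ has rank $r$ and entries in $\Zi$, the product of its $r$ singular values is at least $1$. Therefore $(n^5\theta)^\ell n^{4r}\ge1$, which gives the claim.
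\end{proof}

\begin{lemma}\label{lem:small}
Let $K\subseteq[n]$ have size $m$, let $1\le\ell\le m$, and let $0<\theta\le n^{-12}$. For each $l\in[d]$,
\[
\Pr\big(s_{m-\ell+1}(A_{KK}-w_l)\le\theta\big)\le n^\ell\exp\Big(-\frac{c\,\ell^2\log(1/\theta)}{\log n}\Big).
\]
\end{lemma}

\begin{proof}
Put $B=A_{KK}-w_l$. For each set $J$ of $\ell$ rows, let $E(J)$ be an $m\times\ell$ matrix whose columns are an orthonormal basis of the kernel of the other rows. Choose it as a function of those other rows.

On the event in question, there is an $\ell\times m$ matrix $G$ with orthonormal rows and $\|GB\|\le\theta$. Let $G_J$ be its $\ell\times\ell$ submatrix with the largest determinant in absolute value. By Cramer's rule, the entries of $G_J^{-1}G$ are bounded by $1$, so $\|G_J^{-1}\|\le n$. The rows of $BE(J)$ outside $J$ vanish, and therefore $\|BE(J)\|\le n\theta$. By Lemma \ref{lem:diss}, $E(J)$ has an $n\theta$-dissociated family of $r\ge\ell\log(1/\theta)/(9\log n)$ rows.

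Now fix $J$ and expose the rows outside $J$. If $E(J)$ has such a family, then Lemma \ref{lem:LO} shows that the rows $B_i$ with $i\in J$ all satisfy $\|B_iE(J)\|\le n\theta$ with probability at most $e^{-cr\ell}$. A union bound over $J$ completes the proof.
\end{proof}

\subsection{Regularization by a matrix of low rank}

Put $q_0:=n^{0.56}$ and $q:=n^{0.6}$. We call $N$ \emph{regular} if the following hold for every $K\subseteq[n]$.
\begin{itemize}
\item For every $l$, the matrix $A_{KK}-w_l$ has fewer than $q_0$ singular values in $[0,n^{-12}]$.
\item For every prime $p$ and every root $\lambda\in\Fp$ of $f$, the matrix $A_{KK}-\lambda$ has corank less than $q_0$ over $\Fp$.
\end{itemize}

\begin{lemma}\label{lem:regular}
$N$ is regular with probability at least $1-\exp(-cn^{1.12})$.
\end{lemma}

\begin{proof}
The first condition follows from Lemma \ref{lem:small} and a union bound. For the second, note that if $p\mid b$, then $A\equiv0$ and $\lambda=1$, so the corank is zero. It is also zero if $p>n^{6dn}$, since $0<|\det f(A_{KK})|\le n^{6dn}$.

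For the remaining primes, $b\xi$ is not constant modulo $p$. A row then lies in a given affine subspace of codimension at least $q_0$ with probability at most $e^{-cq_0}$, as one sees by exposing all but $q_0$ suitable coordinates (Odlyzko \cite{Odl}). If the corank is at least $q_0$, then some $q_0$ rows lie in the span of the others, and this span has codimension at least $q_0$. This has probability at most $2^ne^{-cq_0^2}$. There are only $\exp(O(dn\log n))$ choices of $(K,p,\lambda)$.
\end{proof}

Let $U$ and $V$ be independent random matrices of sizes $n\times q$ and $q\times n$, with independent entries uniform on $\{b,2b,\dots,2n^{20}b\}$. Put $\tA:=A+UV$. For $K\subseteq[n]$, let $U_K$ and $V_K$ consist of the rows of $U$ and the columns of $V$ indexed by $K$. With $K$ understood, write
\[
R_l:=(\tA_{KK}-w_l)^{-1},\qquad \Delta_l:=\det(\tA_{KK}-w_l).
\]
By \eqref{eq:nonsing} these are well defined, and $1\le|\Delta_l|\le n^{O(n)}$.

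\begin{definition}
The set $K$ is \emph{good} if $\|R_l\|\le n^{62}$ for all $l$ and, for every prime $p$ and every root $\lambda\in\Fp$ of $f$, both
\[
\begin{pmatrix}\tA_{KK}-\lambda\\ V_K\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}\tA_{KK}-\lambda& U_K\end{pmatrix}
\]
have rank $|K|$ over $\Fp$.
\end{definition}

\begin{proposition}\label{prop:good}
Fix a regular $N$ and a set $K\subseteq[n]$. Then $K$ is good with probability at least $1-n^{-10}$ over the choice of $U$ and $V$.
\end{proposition}

The proof is routine, and is given in Appendix \ref{app:good}.

\section{Proof of Theorem \ref{thm:joint}}\label{sec:joint}

We use the parameters
\[
\kappa:=n^{1.035},\quad\tau:=n^{0.95},\quad\eta:=n^{0.93},\quad k:=n^{0.78},\quad u:=n^{0.71},\quad\Theta:=dn\log n.
\]
They satisfy $q\le u\le k/3$ and
\begin{equation}\label{eq:param}
kd\log n+\frac{\Theta\sqrt\kappa}{u}=O(\eta),\qquad
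\eta d\log^2n+\frac{k\Theta}{\eta}\,d\log n+\frac{u\Theta}{k}=O(\kappa).
\end{equation}

Suppose that the event in Theorem \ref{thm:joint} has probability greater than $e^{-\kappa}$. By Lemma \ref{lem:regular}, its intersection with the event that $N$ is regular has probability at least $e^{-2\kappa}$. \emph{For the rest of this section, $N$ is conditioned on this intersection.} Choose $U,V$ independently of $N$. Relabel the rows and columns of $M$ and $N$ by a single independent uniform permutation $\pi$, and put $\Pi:=(\pi,U,V)$.

All entropies and informations below are conditional on $\Pi$, and we omit $\Pi$ from the notation. They are unchanged when the indices in $[n]$ are permuted, a fact we refer to as \emph{symmetry}. By the chain rule,
\begin{equation}\label{eq:budget}
D(N_E\mid N_{E^c})\le2\kappa\quad\text{for every set $E$ of positions.}
\end{equation}
Given $\Pi$, every variable that we consider takes at most $e^{O(n^2)}$ values. By Proposition \ref{prop:good} and Lemma \ref{lem:cont}, we may therefore ignore the event that a specified set $K$ is not good, at a cost of $O(1)$ in each entropy estimate. We do so without further comment.

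Let $K,P\subseteq[n]$ be disjoint. Our main object is $\cD=\cD(K,P):=(\cD_l)_{l\in[d]}$, where
\[
\cD_l:=\begin{pmatrix}\tA_{PK}\\V_K\end{pmatrix}R_l\begin{pmatrix}\tA_{KP}&U_K\end{pmatrix}.
\]
Note that $\cD$ does not involve $N_{PP}$. Write $\mathcal O:=\cD(K,\emptyset)=(V_KR_lU_K)_l$. For an integer column vector $y$ and an integer row vector $x$ indexed by $K$, define the \emph{markers}
\[
\alpha(y):=(V_KR_ly)_{l\in[d]},\qquad\beta(x):=(xR_lU_K)_{l\in[d]}.
\]
These are additive maps into $\C^{qd}$. For $i\notin K$ put $\alpha_i:=\alpha(\tA_{Ki})$ and $\beta_i:=\beta(\tA_{iK})$. For a fixed $j\in K$ put $g:=\alpha(e_j)$ and $g':=\beta(e_j^T)$. Finally, if $|K|=m$ and $|P|=s$, let
\[
F(m,s):=H(\cD(K,P)),\qquad\Gamma(m):=\sum_{l=1}^d\E\log|\Delta_l|^2=O(\Theta).
\]
We shall see that $\Gamma(m)$ is essentially the largest entropy that a marker can have given $\mathcal O$.

The following two propositions contradict each other, and so prove Theorem \ref{thm:joint}. In both of them, $|P|=s$ and $K=[n]\setminus P$.

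\begin{proposition}\label{prop:lower}
There is $s\in[u,2k]$ such that $H(g\mid\cD)\ge\Gamma(n-s)-O(\kappa)$.
\end{proposition}

\begin{proposition}\label{prop:upper}
For every $s\in[u,2k]$, we have $H(g\mid\cD)\le\Gamma(n-s)+O(\kappa)-cn^{1.04}/\log n$.
\end{proposition}

\subsection{Counting resolvent entries}

\begin{lemma}\label{lem:arith}
Let $K$ be good, and let $l\in[d]$.
\begin{enumerate}
\item For an integer matrix $X$ with $r$ rows and columns indexed by $K$, we have
\[
XR_l\Zi^K+\Zi^r=XR_lU_K\Zi^q+\Zi^r.
\]
This lattice contains $\Zi^r$ with index at most $|\Delta_l|^2$. In particular, it has at most $|\Delta_l|^2(3\rho)^{2r}$ points of norm at most $\rho$, for every $\rho\ge1$.
\item For integer vectors $x,y$, the class of $xR_ly$ modulo $\Zi$ is determined by $\mathcal O$, $\beta(x)$ and $\alpha(y)$.
\item If $y\in\Z^K$ and $\alpha(y)=0$, then $y\in f(\tA_{KK})\Z^K$. This lattice has index $\prod_l|\Delta_l|^2$ in $\Z^K$.
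\end{enumerate}
\end{lemma}

\begin{proof}
Put $B=\tA_{KK}-w_l$. By goodness, the columns of $B$ and $U_K$ span modulo every prime of $\Zi$, so they generate $\Zi^K$. The same holds for the rows of $B$ and $V_K$. This gives the identity in the first part. The index bound holds because $\Zi^K/B\Zi^K$, which has order $|\Delta_l|^2$, maps onto the quotient by $\Zi^r$.

For the second part, generation by rows shows that some $t\in\Zi^q$ satisfies $tV_KR_lU_K\equiv xR_lU_K$ modulo $\Zi^q$. Choose such a $t$ as a function of $\mathcal O$ and $\beta(x)$. Writing $y=By_0+U_Ky_1$ with Gaussian integer vectors $y_0,y_1$, we see that $(x-tV_K)R_ly\in\Zi$. Thus $xR_ly\equiv tV_KR_ly$ modulo $\Zi$.

For the third part, let $v=f(\tA_{KK})^{-1}y\in\Q^K$. The equations $\alpha(y)=0$, their complex conjugates, and partial fractions give $V_K\tA_{KK}^{\,a}v=0$ for $0\le a<2d$. Suppose that $v\notin\Z^K$. Let $v'$ be its least positive integer multiple in $\Z^K$, and let $p$ be a prime dividing the multiplier. Modulo $p$, we have $v'\ne0$ and $f(\tA_{KK})v'=0$. So the vectors $\tA_{KK}^{\,a}v'$ with $a<2d$ span a non-zero invariant subspace, which is annihilated by $V_K$ and by $f(\tA_{KK})$. An eigenvector in this subspace over $\Fp$ contradicts goodness. Finally, $\det f(\tA_{KK})=\prod_l|\Delta_l|^2$.
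\end{proof}

The first part and its transpose show that, for a random integer vector with entries of size $n^{O(1)}$,
\begin{equation}\label{eq:cap}
H(\alpha(y)\mid\mathcal O),\ H(\beta(x)\mid\mathcal O)\le\Gamma(m)+O(\eta).
\end{equation}
They also show that any marker of an integer vector with entries of size $n^{O(d)}$ lies in a set of size $e^{O(\Theta)}$ determined by $\mathcal O$. We call a tuple of boundedly many such markers \emph{tame}.

\begin{lemma}\label{lem:F}
Let $|K|=m\ge2$ and $|P|=s\le2k$. Then $F(m,s)=O((q+s)\Theta)$ and $|\Gamma(m)-\Gamma(m-1)|=O(d\log n)$. Moreover,
\begin{align}
F(m,s+1)-F(m,s)&\ge H(\alpha_i,\beta_i\mid\cD)\qquad\text{if }i\notin K\cup P,\label{eq:outer}\\
F(m-1,s+1)-F(m,s)&\le H(g\mid\cD)+H(g'\mid\cD)+O(\eta).\label{eq:inner}
\end{align}
\end{lemma}

\begin{proof}
Modulo integers, $V_KR_lU_K$ defines a homomorphism $\Z^{2q}\to(\Q/\Z)^{2q}$ whose image has some order $h\le n^{O(n)}$. The group $\Z^{2q}$ has at most $h^{2q}$ subgroups of index $h$, and each quotient has $h^{2q}$ homomorphisms to $(\Q/\Z)^{2q}$. There are $n^{O(q^2)}$ choices for the integer parts. Hence $F(m,0)=O(q\Theta)$.

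Adding an index $i$ to $P$ adds $\alpha_i$, $\beta_i$ and $(2s+1)d$ further entries to $\cD$. This gives \eqref{eq:outer}. By Lemma \ref{lem:arith}, each further entry has only $n^{O(1)}$ possible values given the markers. The bound on $F(m,s)$ follows from \eqref{eq:cap}.

Now remove $j$ from $K$. The new resolvent, padded with zeros, is
\[
R_l-\frac{R_le_je_j^TR_l}{(R_l)_{jj}}.
\]
We also have $R_l\tA_{Kj}=e_j+w_lR_le_j$, and similarly for the row $\tA_{jK}$. Therefore $\cD(K\setminus\{j\},P\cup\{j\})$ is determined by $\cD,g,g'$, the entries $N_{jP},N_{Pj},N_{jj}$, and the numbers
\[
(R_l)_{jj},\qquad\tA_{iK}R_le_j,\qquad e_j^TR_l\tA_{Ki}\qquad(i\in P,\ l\in[d]).
\]
Each of these numbers has $n^{O(1)}$ possible values given $\cD,g,g'$. This proves \eqref{eq:inner}.

Finally, removing $j$ multiplies $\Delta_l$ by $(R_l)_{jj}$, whose reciprocal is a Schur complement with respect to $K\setminus\{j\}$. Both numbers are at most $n^{O(1)}$ in modulus when $K$ and $K\setminus\{j\}$ are good. This gives the bound on $\Gamma$.
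\end{proof}

\subsection{Slow growth forces maximal entropy}

For $m\le m_0:=n-k-3u$, define
\[
\Phi(m):=\frac1u\sum_{s=k}^{k+u-1}F(m,s+1).
\]

\begin{proposition}\label{prop:plateau}
If $n/2\le m\le m_0$ and $\Phi(m)-\Phi(m-1)\le\eta$, then $\Phi(m)\ge2k\Gamma(m)-O(k\kappa)$.
\end{proposition}

Fix such an $m$, a set $K$ of size $m$, and nested sets $P_0\subset P_1\subset\dots\subset P_{k+u}$ disjoint from $K$, with $|P_s|=s$. We call the remaining indices \emph{spare}; there are at least $2u$ of them. We give them the labels $1,2,\dots$. Put
\[
\bH(X):=\frac1u\sum_{s=k}^{k+u-1}H\big(X\mid\cD(K,P_s)\big).
\]
This is the entropy of $X$ conditional on $s$ and $\cD(K,P_s)$, where $s$ is uniformly random, so it satisfies all the usual inequalities. Define $\bar I$ and $\overline{\TC}$ in the same way, and put
\[
h:=\bH(\alpha_1),\qquad\gamma:=\bH(g),\qquad\gamma':=\bH(g').
\]
Averaging \eqref{eq:outer} and \eqref{eq:inner} over $s$, and using the hypothesis on $\Phi$, we obtain
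\begin{equation}\label{eq:plateau}
\bH(\alpha_1,\beta_1)\le\gamma+\gamma'+O(\eta).
\end{equation}

We first record two forms of approximate independence.

\begin{lemma}\label{lem:pin}
Let $i$ be spare. Let $X$ be a tame tuple whose definition involves only indices in $K$ and spare indices other than $i$. Then $\bar I(X;\alpha_i,\beta_i)=O(\eta)$.
\end{lemma}

\begin{proof}
Exchange $i$ with the element of $P_{s+1}\setminus P_s$. By symmetry,
\[
I\big(X;\alpha_i,\beta_i\mid\cD(K,P_s)\big)\le H\big(X\mid\cD(K,P_s)\big)-H\big(X\mid\cD(K,P_{s+1})\big).
\]
The sum over $s$ telescopes and is at most $H(X\mid\mathcal O)=O(\Theta)$. Now divide by $u$.
\end{proof}

For $\omega\in\Xi$ and $i\in\{1,2\}$, let $a_i^\omega$ be the value that $\alpha_i$ takes when the entry $N_{ji}$ is replaced by $\omega$. Thus
\begin{equation}\label{eq:flip}
a_i^{\omega'}=a_i^\omega+b(\omega'-\omega)g.
\end{equation}

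\begin{lemma}\label{lem:resample}
Let $\psi(g,\alpha_1,\alpha_2,\beta_1)$ be a tuple of boundedly many fixed integer combinations of $g,\alpha_1,\alpha_2$, possibly together with $\beta_1$. If $\omega,\omega'$ are independent copies of $\xi$, then
\[
\E_{\omega,\omega'}\,\bH\big(\psi(g,a_1^\omega,a_2^{\omega'},\beta_1)\big)=\bH\big(\psi(g,\alpha_1,\alpha_2,\beta_1)\big)+O(\eta).
\]
\end{lemma}

\begin{proof}
Let $K'=K\cup P_{k+u}\cup\{1,2\}$. Let $\delta$ be the relative entropy $D$ of an off-diagonal entry of $N_{K'K'}$ given all the other entries of $N_{K'K'}$. By symmetry, $\delta$ does not depend on the entry.

Choose disjoint sets $J_1,J_2$ of size $u/2$ outside $K'$, and expand $D(N_{J_1J_2}\mid\text{all other entries})$ by the chain rule. In the term for the position $(j_1,j_2)$, we condition on all the other entries of a principal submatrix of size $|K'|$, namely the one indexed by $j_1$, $j_2$ and $|K'|-2$ elements of $K'$. By symmetry, each term is at least $\delta$. So \eqref{eq:budget} gives $\delta=O(\kappa/u^2)$.

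By Pinsker's inequality, replacing $N_{j1},N_{j2}$ by fresh independent copies $\omega,\omega'$ of $\xi$ changes the law of $(\Pi,N_{K'K'})$ by $O(\sqrt\kappa/u)$ in total variation. Since $\psi$ is tame, Lemma \ref{lem:cont} shows that its entropy changes by $O(\Theta\sqrt\kappa/u)=O(\eta)$. Conditioning on $\omega,\omega'$ changes it by only $O(1)$.
\end{proof}

The next lemma is the key step. It says that the marker of a column has small doubling.

\begin{lemma}\label{lem:doubling}
We have $\gamma=h+O(\eta)$ and $\bH(\beta_1\mid\alpha_1)\ge\gamma'-O(\eta)$. Moreover,
\begin{equation}\label{eq:three}
\bH(\alpha_1+\alpha_2-\lambda\alpha_3)\le h+O(\eta)\qquad\text{for }\lambda\in\{1,2\}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:pin} and \ref{lem:resample}, the averages over $\omega,\omega'$ of $\bar I(g;a_1^\omega,\beta_1)$ and of $\overline{\TC}(g,a_1^\omega,a_2^{\omega'})$ are $O(\eta)$. These quantities are non-negative and $\Xi$ is finite. Hence, for \emph{all} $\omega,\omega'\in\Xi$,
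\begin{equation}\label{eq:indep}
\bar I(g;a_1^\omega,\beta_1)=O(\eta),\qquad\overline{\TC}(g,a_1^\omega,a_2^{\omega'})=O(\eta).
\end{equation}
If $\omega'\ne\omega$, then \eqref{eq:flip} and \eqref{eq:indep} give
\begin{equation}\label{eq:each}
\bH(a_1^\omega\mid\beta_1)\ge\bH(a_1^\omega\mid a_1^{\omega'},\beta_1)=\bH(g\mid a_1^{\omega'},\beta_1)\ge\gamma-O(\eta).
\end{equation}
Averaging over $\omega$ with Lemma \ref{lem:resample} gives $h\ge\bH(\alpha_1\mid\beta_1)\ge\gamma-O(\eta)$. The same argument for rows gives $\bH(\beta_1\mid\alpha_1)\ge\gamma'-O(\eta)$. Substituting the latter into \eqref{eq:plateau} yields $h\le\gamma+O(\eta)$. Thus $\gamma=h+O(\eta)$.

By \eqref{eq:each}, each $\bH(a_1^\omega)$ is at least $h-O(\eta)$. Their average is $h+O(\eta)$. So $\bH(a_i^\omega)=h+O(\eta)$ for every $\omega$ and $i\in\{1,2\}$.

Fix $\omega'\ne\omega$. Apply \eqref{eq:tri} with $X=a_1^\omega$, $Y=-a_2^\omega$ and $Z=b(\omega-\omega')g$. Then $X-Z=a_1^{\omega'}$ and $Y+Z=-a_2^{\omega'}$, so \eqref{eq:indep} gives
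\[
\bH(a_1^\omega-a_2^\omega)\le2h-\gamma+O(\eta)=h+O(\eta).
\]
Next apply \eqref{eq:KV} with $X=a_2^\omega$, $Y=-a_1^\omega$ and $Z=b(\omega'-\omega)g$. This gives $\bH(a_2^{\omega'}-a_1^\omega)\le h+O(\eta)$. We now have this bound for all pairs $\omega,\omega'$, so Lemma \ref{lem:resample} gives
\[
\bH(\alpha_1-\alpha_2)\le h+O(\eta).
\]
By Lemma \ref{lem:pin}, $\overline{\TC}(\alpha_1,\alpha_2,\alpha_3)=O(\eta)$. Therefore \eqref{eq:KV} and symmetry give $\bH(\alpha_3-\alpha_1-\alpha_2)\le h+O(\eta)$, which is \eqref{eq:three} for $\lambda=1$.

For $\lambda=2$, apply \eqref{eq:tri} with $X=\alpha_1-\alpha_3$, $Y=\alpha_2-\alpha_3$ and $Z=\alpha_4$. Up to sign and symmetry, both $X-Z$ and $Y+Z$ are covered by the case $\lambda=1$. Also, $\bH(Z\mid X,Y)\ge h-O(\eta)$ by Lemma \ref{lem:pin}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:plateau}]
We combine spare columns into a vector that is spread over a very large box. Let $C_0$ be a large constant, and put $T_0=C_0d\log n$, $r_0=C_0\log n$ and $T=r_0T_0$. Take spare indices $i_1,\dots,i_T$ other than $1$ and $2$. Give the first $r_0$ of them weight $1$, the next $r_0$ weight $2$, and so on up to weight $2^{T_0-1}$. Let $y_*$ be the weighted sum of the columns $\tA_{Ki_t}$. By Horner's rule, $\alpha(y_*)=x_1$, where
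\[
x_t=\alpha_{i_t}+\lambda_tx_{t+1},\qquad\lambda_t\in\{1,2\},\qquad x_{T+1}=0.
\]
All the $x_t$ are tame. Apply \eqref{eq:tri} with $X=\alpha_1+\alpha_{i_t}$, $Y=\lambda_tx_{t+1}$ and $Z=\lambda_t\alpha_2$. By \eqref{eq:three}, Lemma \ref{lem:pin} and symmetry,
\[
\bH(\alpha_1+x_t)\le\big(h+O(\eta)\big)+\bH(\alpha_2+x_{t+1})-\big(h-O(\eta)\big)=\bH(\alpha_1+x_{t+1})+O(\eta).
\]
Summing over $t$ and using \eqref{eq:param}, we get
\begin{equation}\label{eq:fatupper}
\bH(\alpha_1+\alpha(y_*))\le h+O(\kappa).
\end{equation}

To bound the left side from below, condition on all entries of $N$ except those in $K\times\{i_1,\dots,i_T\}$. This fixes $\alpha_1$ and every $\cD(K,P_s)$. Write $\xi=a_0+b_0\xi_0$, where $\xi_0$ is integer-valued and takes both parities. Then $y_*$ is a fixed vector plus $bb_0\zeta$, where $\zeta\in\Z^K$ is the corresponding weighted sum of the variables $\xi_0$.

Suppose first that the unexposed entries are independent copies of $\xi$. Then the coordinates of $\zeta$ are independent and of size $O(r_02^{T_0})$. A sum of $r_0$ copies of $\xi_0$ has each parity with probability at most $1/2+1/n$. Reading binary digits from the lowest, we see that each coordinate of $\zeta$ takes any given value with probability at most $(1/2+1/n)^{T_0}$.

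By Lemma \ref{lem:arith}, each fibre of $\alpha$ lies in a coset of $f(\tA_{KK})\Z^K$. This lattice has a fundamental parallelepiped of diameter $n^{O(d)}\le2^{T_0}$. Comparing volumes, a coset contains at most $O(r_02^{T_0})^m/\prod_l|\Delta_l|^2$ possible values of $\zeta$. So each value of $\alpha(y_*)$ has probability at most $e^{O(n\log n)}/\prod_l|\Delta_l|^2$.

For the actual law of the unexposed entries, \eqref{eq:DP} and \eqref{eq:budget} now give
\[
\bH(\alpha_1+\alpha(y_*))\ge\Gamma(m)-O(\kappa).
\]
Together with \eqref{eq:fatupper}, this shows that $h\ge\Gamma(m)-O(\kappa)$. By Lemma \ref{lem:doubling}, $\gamma\ge\Gamma(m)-O(\kappa)$. The same argument for rows gives $\gamma'\ge\Gamma(m)-O(\kappa)$. Hence
\[
\bH(\alpha_1,\beta_1)\ge h+\gamma'-O(\eta)\ge2\Gamma(m)-O(\kappa).
\]
Finally, $H(\alpha_1,\beta_1\mid\cD(K,P_s))$ is non-increasing in $s$. So \eqref{eq:outer} gives
\[
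\Phi(m)\ge F(m,k)\ge k\,\bH(\alpha_1,\beta_1)\ge2k\Gamma(m)-O(k\kappa).\qedhere
\]
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
By Lemma \ref{lem:F}, $0\le\Phi(m)=O(k\Theta)$. So there is a largest $m_*\le m_0$ with $\Phi(m_*)-\Phi(m_*-1)\le\eta$, and it satisfies
\[
n-m_*=O(k\Theta/\eta)=o(n),\qquad\Phi(m_0)\ge\Phi(m_*).
\]
By Lemma \ref{lem:F} and \eqref{eq:param}, we have $\Gamma(m)=\Gamma(n)+O(\kappa)$ for all $m\ge m_*$.

Put $G(s):=F(n-s,s)$. Proposition \ref{prop:plateau} gives
\[
G(k+3u)=F(m_0,k+3u)\ge\Phi(m_0)\ge\Phi(m_*)\ge2k\Gamma(n)-O(k\kappa).
\]
On the other hand, $G(u)=O(u\Theta)=O(k\kappa)$. Averaging the $k+2u$ increments in between, and using $u\Theta/k=O(\kappa)$, we find $s\in[u,k+3u)$ with
\[
G(s+1)-G(s)\ge2\Gamma(n)-O(\kappa).
\]
By \eqref{eq:inner}, the left side is at most $H(g\mid\cD)+H(g'\mid\cD)+O(\eta)$. By \eqref{eq:cap}, $H(g'\mid\cD)\le\Gamma(n)+O(\kappa)$. The proposition follows.
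\end{proof}

\subsection{The upper bound}

So far we have not used that $A-w_l$ is nearly singular. We now resample part of the $j$th row. This leaves the law of $\cD$ unchanged, but moves $\cD$ by a multiple of a vector that contains $g$. Near-singularity of the original matrix then confines this vector to a thin slab.

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Let $W:=N_{PP}$ and $r:=N_{jP}$, and let $Z$ consist of all the other entries of $N$. Let $r'$ be a copy of $r$ that is conditionally independent of $N$ given $(\Pi,Z)$. Put $t:=b(r'-r)$, and extend it by zeros to a row vector of whatever length is needed. Let $A':=A+e_jt$, and let $\cD'$ be defined from $A'$ in the way that $\cD$ is defined from $A$. Then $(\Pi,\cD')$ has the same law as $(\Pi,\cD)$.

\smallskip
\noindent\emph{Step 1: revealing $W$.} Put
\[
X:=\begin{pmatrix}\tA_{PK}\\V_K\end{pmatrix},\qquad\hat g_l:=XR_le_j,\qquad\hat g:=(\hat g_l)_l.
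\]
Then $\hat g$ contains $g$, and $\cD'_l=\cD_l+\hat g_lt$. Consequently,
\[
H(\cD)+H(g\mid\cD)\le H(\cD,\hat g,t)=H(\cD',\hat g,t)\le H(\cD')+O(k)+H(\hat g\mid\cD',t).
\]
The triple $(\cD',\hat g,t)$ is a function of $(\Pi,Z,r,r')$. By \eqref{eq:budget},
\[
I(W;\hat g\mid\cD',t)\le I(W;Z,r,r')=I(W;Z,r)\le2\kappa.
\]
Since $H(\cD')=H(\cD)$, we conclude that
\begin{equation}\label{eq:reveal}
H(g\mid\cD)\le\sum_{l=1}^dH(\hat g_l\mid\cD',t,W)+O(\kappa).
\end{equation}

\smallskip
\noindent\emph{Step 2: the resampling is visible.} Fix $l$ and put $\theta:=e^{-\tau/3}$. Since $N$ lies in the event of Theorem \ref{thm:joint}, there is a unit vector $v$ with $\|(A-w_l)v\|\le be^{-\tau}$. By Lemma \ref{lem:diss}, $v$ has a $\theta$-dissociated set $I$ of at least $\tau/(24\log n)$ coordinates. Choose $v$ and $I$ before applying the relabelling $\pi$. We claim that the event
\[
\mathcal T:=\{|tv|>\theta\}
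\]
has probability $1-o(1)$.

The variable $|I\cap P|$ is hypergeometric with mean at least $u\tau/(24n\log n)$. So $|I\cap P|\ge n^{0.65}$ with probability $1-o(1)$. In that case, if $r'$ consisted of independent copies of $\xi$, then by Lemma \ref{lem:LO} the event $\mathcal T$ would fail with probability at most $\exp(-cn^{0.65})$.

To pass to the actual law of $r'$, put $P'=P\cup\{j\}$. For $i\in P'$, let $L_i$ be the union of the $i$th row and the $i$th column of the block $P'\times P'$. Each position lies in at most two of these sets. By the chain rule, Shearer's inequality, symmetry and \eqref{eq:budget},
\[
D(r\mid Z)\le D\big(N_{L_j}\mid\text{entries outside }P'\times P'\big)\le\frac{4\kappa}{s+1}=o(n^{0.65}).
\]
The claim now follows from the first inequality in \eqref{eq:DP}, applied conditionally on $(\Pi,N)$.

\smallskip
\noindent\emph{Step 3: the slab.} By Lemma \ref{lem:arith}, the lattice $\Lambda:=XR_l\Zi^K+\Zi^{s+q}$ is determined by $\cD'$. The vector $\hat g_l$ lies in the set $\Omega$ of points of $\Lambda$ of norm at most $n^{C}$, and
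\begin{equation}\label{eq:Omega}
|\Omega|\le|\Delta_l|^2n^{O(k)}.
\end{equation}
We show that on $\mathcal T$ it lies in a much smaller set.

Let $Q$ be a set of $q$ new indices, and consider the bordered matrices
\[
\mathcal M:=\begin{pmatrix}\tA-w_l&U\\V&I_q\end{pmatrix},\qquad\mathcal M':=\mathcal M+e_jt,
\]
indexed by $[n]\cup Q$. By \eqref{eq:nonsing}, $\det\mathcal M'=\det(A'-w_l)\ne0$. The Schur complement of the $K\times K$ block of $\mathcal M'$ is
\[
\Sigma:=\mathcal M_{P\cup Q,\,P\cup Q}-\cD'_l.
\]
It is invertible, and it is determined by $(\Pi,W,\cD')$. On $\mathcal T$ we have $t\ne0$. So there are a unit row vector $a$ and a scalar $c_1$, both determined by $(\Pi,W,\cD',t)$, with $a\Sigma=c_1t$.

Extend $a$ to a row vector $x$ indexed by $[n]\cup Q$ by setting $x_K:=-aXR_l$. Then $x\mathcal M'=c_1t$ and $x_j=-a\hat g_l$. Therefore
\[
x\mathcal M=c_2t,\qquad\text{where }c_2:=c_1+a\hat g_l.
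\]
Let $y$ be the restriction of $x$ to $[n]$. The columns in $Q$ give $x_Q=-yU$, and the columns in $[n]$ then give
\[
y(A-w_l)=c_2t.
\]
Since $a=(y_P,-yU)$ is a unit vector and $K$ is good, we have $n^{-O(1)}\le\|y\|\le n^{O(1)}$. Multiplying the last display by $v$ and using $\mathcal T$ gives $|c_2|\le b\|y\|e^{-2\tau/3}$. This has two consequences. First,
\[
\hat g_l\in\Omega':=\big\{\upsilon\in\Omega:\ |c_1+a\upsilon|\le e^{-\tau/2}\big\},
\]
and $\Omega'$ is determined by $(\Pi,W,\cD',t)$. Second, $\|y(A-w_l)\|\le\theta\|y\|$.

By Lemma \ref{lem:diss} applied to $(A-w_l)^T$, the vector $y$ has a $\theta\|y\|$-dissociated set $I'$ of at least $\tau/(24\log n)$ coordinates. Each coordinate of $y$ has the form $y_i=a\upsilon_i$, with $\upsilon_i\in\Lambda$ of norm $n^{O(1)}$. Indeed, we can take $\upsilon_i=e_i$ for $i\in P$ and $\upsilon_i=-XR_le_i$ for $i\in K$.

Since $\theta\|y\|>2e^{-\tau/2}$, the translates of $\Omega'$ by the $2^{|I'|}$ subset sums of $(\upsilon_i)_{i\in I'}$ are pairwise disjoint. They all consist of points of $\Lambda$ of norm $n^{O(1)}$. Hence, on $\mathcal T$,
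\begin{equation}\label{eq:Omegaprime}
|\Omega'|\le|\Delta_l|^2\,n^{O(k)}\,2^{-\tau/(24\log n)}.
\end{equation}

Revealing whether $\mathcal T$ holds costs at most $\log2$. So Step 2, \eqref{eq:Omega} and \eqref{eq:Omegaprime} give
\[
H(\hat g_l\mid\cD',t,W)\le\E\log|\Delta_l|^2+O(k\log n)-\frac{c\tau}{\log n}.
\]
Sum over $l$ and substitute into \eqref{eq:reveal}. Since $d\tau\ge n^{1.04}$, this proves the proposition, and with it Theorem \ref{thm:joint}.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and its corollary}\label{sec:main}

After scaling, we may assume that $\xi$ is integer-valued. We use the preceding results with $M=0$, and $N_n$ again has independent entries. Call a sequence of events \emph{typical} if their complements have probability $o(\exp(-n^{1.03}))$.

Let $s_j(z)$ be the singular values of $N_n/(\sigma\sqrt n)-z$. For $0<\delta<1$, put
\[
L_n(z):=\frac1n\sum_{j=1}^n\log s_j(z)=\int\log|z-\lambda|\,d\mu_n(\lambda),\qquad
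L_{n,\delta}(z):=\frac1n\sum_{j=1}^n\log\max\{s_j(z),\delta\}.
\]
Then $L_n$ is subharmonic, $L_n\le L_{n,\delta}$, and $L_{n,\delta}$ is $\delta^{-1}$-Lipschitz. Let $L(z):=\int\log|z-\lambda|\,d\mu_\infty(\lambda)$, which is a continuous function.

We use two known results. The first (see \cite[Section 4]{BC}) concerns centered entries. For all $z$ in a set $\mathcal Z_0$ of full measure, the empirical distribution of the $s_j(z)$ converges almost surely to a deterministic measure $\nu_z$ with $\int\log s\,d\nu_z(s)=L(z)$. The second is Talagrand's inequality \cite{Tal}. A convex $1$-Lipschitz function of independent copies of $\xi$ deviates from its mean by more than $t$ with probability at most $Ce^{-ct^2}$.

\subsection{The regularized logarithmic determinant}

\begin{lemma}\label{lem:reg}
Let $z\in\mathcal Z_0$, let $0<\delta<1$, and put $L_\delta(z):=\int\log\max\{s,\delta\}\,d\nu_z(s)$. For every $\epsilon>0$, the event $|L_{n,\delta}(z)-L_\delta(z)|\le\epsilon$ is typical.
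\end{lemma}

\begin{proof}
We argue as in \cite{GZ}. Centering the entries is a perturbation of rank one, so by interlacing it changes $L_{n,\delta}(z)$ by $O(\log n/n)$. For centered entries, $\E\frac1n\sum_js_j(z)^2$ is bounded. It follows that $\E L_{n,\delta}(z)\to L_\delta(z)$.

The function $\log\max\{s,\delta\}$ is a difference of two convex, non-decreasing, $\delta^{-1}$-Lipschitz functions of $s\ge0$. For each such function $\phi$, the quantity $\frac1n\sum_j\phi(s_j(z))$ is a convex function of the entries with Lipschitz constant $O(1/(\delta n))$. By Talagrand's inequality, it deviates from its mean by $\epsilon/4$ with probability at most $C\exp(-c\epsilon^2\delta^2n^2)$.
\end{proof}

\subsection{The small singular values}

\begin{lemma}\label{lem:point}
Fix $z$ with $\Im z>0$. Typically, there is a point $z'$ with $|z'-z|\le n^{-1/3}$ such that
\[
L_n(z')\ge L_{n,\delta}(z')-C\delta-o(1)\qquad\text{for all }0<\delta<1,
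\]
where the $o(1)$ term is deterministic.
\end{lemma}

\begin{proof}
Choose distinct points $z_1,\dots,z_d\in b^{-1}+\Zi$ within distance $O(d)$ of $\sigma\sqrt n\,z$. By Theorem \ref{thm:joint}, typically some $l$ satisfies $s_n(N_n-z_l)>e^{-\tau}$. Put $z'=z_l/(\sigma\sqrt n)$ for this $l$. The two estimates that follow hold typically for all $l\in[d]$ at once, by a union bound. We need to bound
\[
n\big(L_{n,\delta}(z')-L_n(z')\big)=\sum_{\ell=1}^n\log_+\frac{\delta}{s_{n-\ell+1}(z')}.
\]

The terms with $\ell<n^{0.045}$ contribute $O(n^{0.045}\tau)=O(n^{0.995})$.

For $n^{0.045}\le\ell\le5n^{0.6}$, apply Lemma \ref{lem:small} with $\theta=n^{-12}\exp(-n^{1.04}/\ell^2)$. The failure probability is at most $\exp(-cn^{1.04}/\log n)$. These terms contribute $O(n^{0.6}\log n+n^{0.995})$.

For the remaining terms, we adapt the negative second moment argument of \cite{TV10}. Let $n^{0.6}\le r<n/3$. By Talagrand's inequality, a row of $N_n-z_l$ is within $c\sqrt r$ of a given subspace of codimension at least $r$ with probability at most $e^{-cr}$. Start with the first $n-r$ rows. As long as possible, delete a row that is within $c\sqrt r$ of the span of the other remaining rows. The probability of making $r$ deletions is at most $n^re^{-cr^2}$: fix the sequence of deleted indices and expose those rows in reverse order.

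Otherwise, we are left with a matrix $B$ of $n'\ge n-2r$ rows, each at distance at least $c\sqrt r$ from the span of the others. The sum of the inverse squares of these distances equals $\sum_js_j(B)^{-2}$, which is therefore at most $Cn/r$. It follows that
\[
s_{n-3r}(N_n-z_l)\ge s_{n'-r}(B)\ge\frac{cr}{\sqrt n}.
\]
Thus, typically, $s_{n-\ell+1}(z')\ge c\ell/n$ for all $\ell>5n^{0.6}$. These terms contribute at most $\sum_\ell\log_+(\delta n/(c\ell))\le C\delta n$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the theorem fails for some $\epsilon$ and infinitely many $n$. Choose a countable dense set $\mathcal Z\subset\mathcal Z_0$ of non-real points. Lemmas \ref{lem:reg} and \ref{lem:point}, with $z\in\mathcal Z$ and rational parameters, give countably many typical events. By a diagonal argument, we can choose deterministic matrices along a subsequence of $n$ that satisfy $\mathrm d(\mu_n,\mu_\infty)>\epsilon$ and eventually lie in each of these events.

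For these matrices, $L_{n,\delta}(z)\to L_\delta(z)$ for all $z\in\mathcal Z$ and all rational $\delta$. By the Lipschitz bound, this extends to all $z\in\mathcal Z_0$. Since $L_\delta\downarrow L$ on $\mathcal Z_0$ as $\delta\downarrow0$, the functions $L_n$ are locally uniformly bounded above and satisfy $\limsup_nL_n\le L$ almost everywhere. Moreover, for every $z\in\mathcal Z$ there are points $z_n'\to z$ with
\[
\liminf_nL_n(z_n')\ge L(z).
\]
For $\Im z>0$ this follows from Lemma \ref{lem:point}. For $\Im z<0$, use the same lemma at $\bar z$ and the fact that $N_n$ is real.

By the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Hor}, a further subsequence of $L_n$ converges in $L^1_{\mathrm{loc}}$ to a subharmonic function $L_*$. We have $L_*\le L$ almost everywhere. The sub-mean value inequality shows that $L_*(z)\ge\limsup_nL_n(z_n')\ge L(z)$ for $z\in\mathcal Z$. Since $L_*$ is upper semicontinuous and $L$ is continuous, $L_*\ge L$ everywhere.

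Hence $L_n\to L$ in $L^1_{\mathrm{loc}}$ along the subsequence. Taking Laplacians gives $\mu_n\to\mu_\infty$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The first part follows from Theorem \ref{thm:main} and \eqref{eq:DP}.

For the second part, changing one entry changes the probability of a matrix by a bounded factor. So the set of matrices within Hamming distance $n^{1.02}$ of the exceptional set has probability at most $(Cn^2)^{n^{1.02}}\exp(-n^{1.03})$.

For the third part, let $\xi$ be Bernoulli with mean $p$. Then $X_n$ has the law of $N_n$ conditioned on all row and column sums being $\lfloor pn\rfloor$. The row sums take this value with probability at least $(c/\sqrt n)^n$. Given the row sums, moving two column sums one step closer together does not decrease the number of matrices; this follows by fixing the other columns and using the unimodality of binomial coefficients. So the constant vector is a most likely vector of column sums, and it has conditional probability at least $(n+1)^{-n}$. We are therefore conditioning on an event of probability $e^{-O(n\log n)}$. Theorem \ref{thm:main} and the Borel--Cantelli lemma complete the proof.
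\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:good}}\label{app:good}

We write $U,V$ for $U_K,V_K$. Both have norm at most $n^{22}$.

\medskip
\noindent\textbf{The rank condition.} Row operations show that the first matrix in the definition of goodness has the same rank if we replace $\tA_{KK}$ by $A_{KK}$. So we must show that $V$ is injective on $\ker(A_{KK}-\lambda)$ over $\Fp$. This kernel is trivial unless $p\mid\det f(A_{KK})$ and $p\nmid b$, which leaves $n^{O(1)}$ pairs $(p,\lambda)$.

For each such pair, the kernel has dimension less than $q_0$, by regularity. A row of $V$ annihilates a given non-zero vector with probability at most $1/2$. So each successive row reduces the dimension of a non-trivial kernel with probability at least $1/2$. The probability that a non-zero vector survives all $q$ rows is at most $q^{q_0}2^{-(q-q_0)}\le e^{-q/2}$. The condition involving $U$ is proved in the same way.

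\medskip
\noindent\textbf{The norm condition.} Fix $l$ and put $B=A_{KK}-w_l$. Let $E$ be the span of the right singular vectors of $B$ with singular values at most $n^{-12}$. By regularity, $\dim E<q_0$.

A fixed unit vector $x$ has a coordinate of modulus at least $n^{-1/2}$, and the possible entries of $V$ are at least $2$ apart. Hence $\Pr(\|Vx\|<n^{-1/2})\le2^{-q}$. The unit sphere of $E$ has an $n^{-23}$-net of size $\exp(O(q_0\log n))$. So, except with probability $e^{-q/2}$, we have $\|Vx\|\ge\|x\|/n$ for all $x\in E$. Fix such a $V$.

Let $x$ be any unit vector. If its component orthogonal to $E$ has norm at least $n^{-24}$, then $\|Bx\|\ge n^{-36}$. Otherwise, $\|Vx\|\ge n^{-2}$. Thus
\begin{equation}\label{eq:tall}
\|Bx\|+\|Vx\|\ge n^{-36}\qquad\text{for every unit vector }x.
\end{equation}

Now fix $i\in K$, and let $x$ be a unit vector annihilated by all rows of $B+UV$ other than the $i$th. We can choose $x$ independently of the $i$th row $U_i$ of $U$. The $i$th column of $R_l=(B+UV)^{-1}$ has norm $1/\rho_i$, where
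\[
\rho_i:=\|(B+UV)x\|=|B_ix+U_iVx|.
\]
If $\|Vx\|\le n^{-60}$, then \eqref{eq:tall} gives $\rho_i\ge\|Bx\|-\|U\|\|Vx\|\ge n^{-37}$. Otherwise, some coordinate of $Vx$ has modulus at least $n^{-61}$. Using the randomness of the corresponding entry of $U_i$, we get $\Pr(\rho_i<n^{-61})\le n^{-20}$.

By a union bound over $i$ and $l$, we have $\|R_l\|\le n^{62}$ for all $l$ except with probability $O(n^{-18})$. This completes the proof. \qed

\end{document}
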